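\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Optimal Synthetic Coresets for Kernel Density Estimation\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A kernel $K$ turns a finite set $P\subset\R^d$ into the density estimate
\[
\Kb_P(x)=\frac1{|P|}\sum_{p\in P}K(x,p).
\]
We ask how many points are needed to reproduce this function with error $\eps$ at every $x$. In high dimensions, a subset of $P$ is known to need $\Theta(\eps^{-2})$ points. We show that $O(\eps^{-4/3})$ equally weighted points suffice if they may be placed freely. This holds in every dimension and for unbounded data, and it covers the Gaussian, Laplace, Mat\'ern and rational quadratic kernels. At the cost of a polylogarithmic factor, one point set serves all bandwidths and all radial kernels that are positive definite in every dimension. The construction takes polynomial time and alternates low-discrepancy colorings with small moves of the points.

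The exponent is optimal for every nonconstant kernel of this class, even with nonnegative weights. For the Gaussian kernel we prove the lower bound $\Omega(\min\{\sqrt d/\eps,\eps^{-4/3}\})$, so the optimal size is $\Theta(\eps^{-4/3})$ whenever $d\ge\eps^{-2/3}$.
\end{abstract}

\section{Introduction}

The cost of storing or evaluating a kernel density estimate (KDE) $\Kb_P$ grows with $|P|$. One therefore wants a much smaller point set with almost the same KDE, which can replace $P$ in later computations. We measure the error in $L_\infty$, so that the guarantee covers every query.

We consider continuous kernels $K(x,p)=\kappa(\norm{x-p})$ with $\kappa(0)=1$ that are positive definite in every dimension. By Schoenberg's theorem \cite{Sch}, these are exactly the mixtures
\[
K=\int K^s\,d\pi(s),\qquad K^s(x,p)=e^{-s\norm{x-p}^2},
\]
where $\pi$ is a probability measure on $[0,\infty)$. We call them \emph{Schoenberg kernels}. The class is closed under changes of bandwidth. Such a kernel is \emph{regular} if, for some $\alpha>0$, we have $1-\kappa(r)=O(r^\alpha)$ as $r\to0$ and $\kappa(r)=O(r^{-\alpha})$ as $r\to\infty$. The Gaussian, Laplace, Mat\'ern and rational quadratic kernels are all regular.

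\begin{flushleft}
\emph{Let $P\subset\R^d$ and $\eps>0$. What is the smallest size of a multiset $Q\subset\R^d$ with
\[
\sup_{x\in\R^d}|\Kb_P(x)-\Kb_Q(x)|\le\eps\,?
\]}
\end{flushleft}
We call such a $Q$ a \emph{synthetic $\eps$-coreset}. The usual definition of a coreset also requires $Q\subset P$. In a \emph{weighted} synthetic coreset, $\Kb_Q(x)$ is replaced by $\sum_{q\in Q}\nu_qK(x,q)$ with arbitrary weights $\nu_q\ge0$.

\subsection{Known results}

Table \ref{tbl} lists the closest results. A random sample of size $O(\eps^{-2})$ works in every dimension \cite{LMST}. Phillips \cite{Phi} improved on sampling in constant dimension by coloring the edges of a geometric matching. Phillips and Tai \cite{PT2} combined positive definiteness with Banaszczyk's theorem \cite{Ban} and obtained subsets of size $O(\eps^{-1}\sqrt{d\log(1/\eps)})$. Karnin and Liberty \cite{KL} removed the logarithm for analytic kernels when the data and the queries are bounded. Bozzai and Rothvoss \cite{BR} reduced it to an iterated logarithm for the Gaussian and Laplace kernels on bounded data.

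Our starting point is Tai's bound of $O(1/\eps)$ for the Gaussian kernel in constant dimension \cite{Tai}. That paper ends by asking about high dimensions and about other kernels.

Subsets need $\Omega(\min\{\sqrt d/\eps,\eps^{-2}\})$ points \cite{PT1,PT2}. Thus, in high dimensions, no way of selecting data points beats sampling in the worst case. These lower bounds do not apply to synthetic coresets. For those, the best dimension-free upper bound of which we are aware is also $O(\eps^{-2})$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Source & Points & Size & $d$\\
\hline
\cite{LMST} & subset & $O(\eps^{-2})$ & any\\
\cite{PT2} & subset & $O(\eps^{-1}\sqrt{d\log(1/\eps)})$ & any\\
\cite{Tai} & subset & $O(\eps^{-1})$ & constant\\
\cite{PT1,PT2} & subset & $\Omega(\min\{\sqrt d/\eps,\eps^{-2}\})$ & any\\
\hline
Theorem \ref{thm:upper} & synthetic, equal weights & $O(\eps^{-4/3})$ & any\\
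Theorem \ref{thm:lower} & synthetic, nonnegative weights & $\Omega(\min\{\sqrt d/\eps,\eps^{-4/3}\})$ & any\\
\hline
\end{tabular}
\caption{Bounds for the Gaussian kernel on unbounded data.}\label{tbl}
\end{table}

\subsection{Related works}

Freely placed points are used in reduced set methods \cite{Bur}, support points \cite{MJ} and Bayesian pseudocoresets \cite{MXMC}. The last of these also shows, for posterior approximation, that subsets can be inadequate in high dimensions. In approximation theory, the basic dimension-free rate for convex combinations of $k$ functions is the Maurey--Barron rate $k^{-1/2}$ \cite{Bar}. Mhaskar \cite{Mha} proved faster rates for radial networks, with constants that may depend on the dimension. Our rate is $k^{-3/4}$, and its constant does not depend on the dimension.

\subsection{Our result}

Throughout, $0<\eps\le1/3$.

\begin{theorem}\label{thm:upper}
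Let $d\ge1$ and let $P\subset\R^d$ be finite.
\begin{itemize}
\item[(a)] For every regular kernel $K$, the set $P$ has a synthetic $\eps$-coreset of size $O(\eps^{-4/3})$. The constant depends only on $K$.
\item[(b)] There is one multiset of size $O(\eps^{-4/3}\log^{O(1)}(1/\eps))$ that is a synthetic $\eps$-coreset of $P$ for all Schoenberg kernels simultaneously. The constants are absolute.
\end{itemize}
In both cases a randomized algorithm finds the coreset with probability at least $0.9$, in expected time polynomial in $|P|$, $d$ and $1/\eps$.
\end{theorem}

Running times refer to real arithmetic with elementary functions and eigendecompositions. In (a), the algorithm uses the mass and the mean of $\pi$ on intervals.

\begin{theorem}\label{thm:lower}
\begin{itemize}
\item[(a)] For the Gaussian kernel and every $d\ge1$, there is a set $P\subset\R^d$ whose weighted synthetic $\eps$-coresets all have size $\Omega(\min\{\sqrt d/\eps,\eps^{-4/3}\})$.
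\item[(b)] For every nonconstant Schoenberg kernel, all sufficiently small $\eps$ and all $d\ge\eps^{-4/3}$, the same holds with size $\Omega(\eps^{-4/3}/\log^{22}(1/\eps))$.
\end{itemize}
\end{theorem}

So the dimension-free exponent is $4/3$ for every nonconstant Schoenberg kernel. For the Gaussian kernel there is a transition at $d=\eps^{-2/3}$. Below it, the subsets of \cite{PT2} are optimal up to a factor $\sqrt{\log(1/\eps)}$, even among weighted synthetic coresets. Above it, the optimal size stays at $\Theta(\eps^{-4/3})$, while the optimal size of a subset grows to $\Theta(\eps^{-2})$.

\section{Preliminaries}

For matrices, $\norm\cdot$, $\norm\cdot_F$ and $\norm\cdot_*$ are the operator, Frobenius and nuclear norms, and $\preceq$ is the semidefinite order. A random vector $X$ is \emph{$\alpha$-subgaussian} if $\Ex e^{\inner yX}\le e^{\alpha^2\norm y^2/2}$ for all $y$. We use the following published results.

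\begin{theorem}[Gram--Schmidt walk \cite{BDGL}]\label{thm:gs}
Given vectors $v_i$ of norm at most $1$, one can sample signs $\sigma_i$ in polynomial time so that $\sum_i\sigma_iv_i$ is $O(1)$-subgaussian.
\end{theorem}

\begin{theorem}[Talagrand's comparison inequality; see {\cite[Section 8.6]{Ver}}]\label{thm:comp}
If $X\in\R^n$ is $1$-subgaussian and $g$ is a standard Gaussian vector, then $\Ex f(X)=O(\Ex f(g))$ for every seminorm $f$.
\end{theorem}

\begin{theorem}[Bandeira, Boedihardjo and van Handel {\cite[Section 2.1]{BBH}}]\label{thm:bbh}
Let $X$ be a centered $n\times n$ matrix with jointly Gaussian entries, where $n\ge2$. Suppose that $\norm{\Ex XX^T},\norm{\Ex X^TX}\le V$ and that the covariance matrix of the $n^2$ entries has norm at most $r$. Then $\Ex\norm X=O(\sqrt V+\sqrt r\log^{3/2}n)$.
\end{theorem}

\begin{theorem}[Talagrand's concentration inequality \cite{Tal}]\label{thm:conc}
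A convex $\Lambda$-Lipschitz function of independent uniform signs differs from its median by at least $t$ with probability at most $4e^{-t^2/(16\Lambda^2)}$.
\end{theorem}

We also need two classical facts. Schur's inequality says that entrywise multiplication by a positive semidefinite matrix with unit diagonal does not increase the operator norm. Markov's polynomial inequality says that $\sup|f'|\le2m^2\sup|f|$ on an interval of length $1$ when $f$ has degree at most $m$.

\section{Proof overview}

This section is informal. As in \cite{Phi,PT2,Tai}, we halve the point set repeatedly. It suffices to replace $n$ points by $n/2$ points of weight two while changing the unnormalized kernel sum by $O(n^{1/4})$. Selection alone can be forced to make an error of order $\sqrt n$.

\subparagraph{Three parts of the error}
We find a subspace $E$ of dimension about $\sqrt n$ such that no direction orthogonal to $E$ carries more than about $\sqrt n$ of the data. We then expand the kernel in the component orthogonal to $E$. Tensor expansions of kernels also appear in \cite{KL,Tai}. The term of degree zero lives in dimension about $\sqrt n$, so a coloring makes it $O(n^{1/4})$. The terms of degree at least two are controlled by a random matrix of variance $\sqrt n$, whose norm is again $O(n^{1/4})$. Only the linear term can be larger.

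\subparagraph{Moving the points}
We cancel the linear term by rotating each point slightly around $E$. Ridge regression gives the rotations. They leave the term of degree zero unchanged and have little effect on the higher terms.

\subparagraph{Handling all scales}
A move that is harmless at a large bandwidth could destroy a tight cluster seen at a small bandwidth. We therefore match the points first, as in \cite{Phi}, and give the two points of a pair opposite colors. We then run the regression on differences within pairs. As a result, each point moves by only about $n^{-1/4}$ times the length of its own pair.

\subparagraph{The lower bound}
We encode a random $B\times B$ zero-one matrix as a point set. Each point stores its row and its column twice, once as a standard basis vector and once in a short code. Nonnegativity forces the points of a coreset to keep the two copies nearly consistent. A small coreset then gives a sparse matrix that is close to the random matrix in nuclear norm. No such matrix exists, by a normed version of matrix rigidity \cite{Val}.

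\section{Proofs}

We state the steps here and prove them in the appendix.

Sections \ref{sec:useful}--\ref{sec:move} use the following setting. Let $L\ge2$ and $n\ge L^{C_0}$, where $C_0$ is a large absolute constant, and put $\lambda=\sqrt n$. We write $X\lesssim Y$ if $X\le L^CY$ for an absolute constant $C$ that does not depend on $C_0$.

We are given at most $n$ points $p_i\in\R^d$, matched in pairs $\{i,i'\}$. Their lengths $\ell_i=\norm{p_i-p_{i'}}$ lie in $[n^{-L},n^L]$, and
\begin{equation}\label{eq:sep}
\norm{p_i-p_k}\ge\min\{\ell_i,\ell_k\}\qquad(i\ne k).
\end{equation}
We are also given a nonempty set $\cS\subset[n^{-L},n^L]$ with $|\cS|\le n^{2/5}$, and weights $\pi_s\ge0$ such that
\[
\sum_{s\in\cS}\pi_s\le1,\qquad\sum_{s\in\cS}\pi_sm_s\le L,\qquad\text{where }m_s=\max\{s,1/s\}^{1/L}.
\]
In this setting, $K=\sum_{s\in\cS'}\pi_sK^s$ for an arbitrary fixed subset $\cS'\subset\cS$, and $\kappa$ is the profile of $K$. The construction will not depend on $\cS'$.

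\subsection{Useful lemmas}\label{sec:useful}

\begin{lemma}\label{lem:color}
Let $\Gamma$ be a positive semidefinite matrix indexed by the points, with diagonal at most $4$. One can sample signs with $\sigma_{i'}=-\sigma_i$ in polynomial time so that the following hold.
\begin{itemize}
\item[(i)] For all vectors $b_i$, we have $\Ex\norm{\sum_i\sigma_ib_i}^2=O(\sum_i\norm{b_i}^2)$.
\item[(ii)] If the Gram matrix of the $b_i$ is $\preceq r\Gamma$, then $\sum_i\sigma_ib_i$ is $O(\sqrt r)$-subgaussian.
\item[(iii)] Let $A_i$ be $n\times n$ matrices whose Frobenius Gram matrix is $\preceq r\Gamma$, and suppose that $\norm{\sum_iA_iA_i^T},\norm{\sum_iA_i^TA_i}\le V$. Then $\Ex\norm{\sum_i\sigma_iA_i}=O(\sqrt V+\sqrt r\log^{3/2}n)$.
\end{itemize}
\end{lemma}

Given a subspace $E$, write each $p\in\R^d$ as $p=u_p+z_p$ with $u_p\in E$ and $z_p\perp E$. Put $\rho_p=\norm{z_p}$ and $\theta_p=z_p/\rho_p$, with $\theta_p=0$ if $\rho_p=0$. For $p=p_i$ we use the subscript $i$. The exponential series gives
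\begin{equation}\label{eq:expand}
K(x,p)=\sum_{j\ge0}K_j(x,p)\inner{\theta_x}{\theta_p}^j,\qquad K_j=\sum_{s\in\cS'}\pi_sK_j^s,
\end{equation}
where
\[
K_j^s(x,p)=e^{-s(\norm{u_x-u_p}^2+\rho_x^2+\rho_p^2)}\frac{(2s\rho_x\rho_p)^j}{j!}.
\]
Each $K_j$ is nonnegative, positive semidefinite and independent of $\theta_x,\theta_p$. Also $\sum_jK_j(x,p)\le1$. Let $H(x,p)$ be the sum of the terms with $j\ge2$ in \eqref{eq:expand}.

Define $w(r)=\min\{r,1/r\}^{1/L}$, with $w(0)=0$, and put $w_i=w(\rho_i)$. Then
\begin{equation}\label{eq:w}
w(r)\le w(r')\max\{r/r',r'/r\},\qquad\min\{\sqrt s\,r,1/(\sqrt s\,r)\}\le m_sw(r).
\end{equation}
Apply the second inequality to $\sum_{j\ge1}2^{-j}K_j^s(p,p)=e^{-s\rho_p^2}-e^{-2s\rho_p^2}$ and to $2sr^2e^{-sr^2}$. Summing over $s$ gives
\begin{equation}\label{eq:decay}
K_j(p,p)\lesssim2^jw(\rho_p)\quad(j\ge1),\qquad|\kappa'(r)|\lesssim w(r)/r.
\end{equation}
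Finally, let
\[
g(\rho,t)=\int_{\rho\sqrt{1-t^2}}^{\rho}w(r)\,\frac{dr}r.
\]
By \eqref{eq:w}, $g(\rho,t)\ge w(\rho)t^2/2$.

\begin{lemma}\label{lem:subspace}
In polynomial time one can find a subspace $E$ with $\dim E\le2L\lambda$ such that $\norm{\sum_iw_i\theta_i\theta_i^T}\le2\lambda$ and $\sum_ig(\rho_i,\inner{\theta_i}v)=O(\lambda)$ for every unit vector $v\perp E$.
\end{lemma}

We fix this subspace from now on.

\subsection{Coloring step}\label{sec:color}

Put $\hat p_i=(u_i,\rho_i,0)\in E\times\R^2$. The kernel $X^s=K^{s/2}-K_0^{s/2}$ is positive semidefinite, so we may write $X^s(x,p)=\inner{\chi^s(x)}{\chi^s(p)}$. Define two positive semidefinite matrices with diagonal at most $1$:
\[
(\Gamma_0)_{ik}=\sum_{s\in\cS}\pi_sK^s(\hat p_i,\hat p_k),\qquad(\Gamma_H)_{ik}=\frac1{|\cS|}\sum_{s\in\cS}X^s(p_i,p_k)^2.
\]
Let $\sigma$ be sampled as in Lemma \ref{lem:color}.

\begin{lemma}\label{lem:zero}
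If $\Gamma\succeq\Gamma_0$, then $\sup_x|\sum_i\sigma_iK_0(x,p_i)|\lesssim\sqrt\lambda$ with probability at least $1-e^{-\lambda}$.
\end{lemma}

\begin{lemma}\label{lem:high}
Let $Z=\sum_{s\in\cS}\pi_s\norm{\sum_i\sigma_i\chi^s(p_i)\chi^s(p_i)^T}$. Then $\sup_x|\sum_i\sigma_iH(x,p_i)|\le2Z$. If $\Gamma\succeq\Gamma_H$, then $\Ex Z\lesssim\sqrt\lambda$.
\end{lemma}

\subsection{Moving step}\label{sec:move}

Let $\phi_s$ be a feature map of $K^s$, and put
\[
a_i=\big(\sqrt{2\pi_ss}\,\rho_ie^{-s\rho_i^2}\phi_s(u_i)\big)_{s\in\cS}.
\]
Define $a_x$ in the same way, but with the components outside $\cS'$ set to zero. Then $K_1(x,p_i)=\inner{a_i}{a_x}$ and $\norm{a_i},\norm{a_x}\le1$. By \eqref{eq:decay} with $\cS'=\cS$, we have $\norm{a_i}^2\lesssim w_i$.

Call a pair \emph{far} if $\min\{\rho_i,\rho_{i'}\}\ge\ell_i$. On far pairs, put $a_i^-=(a_i-a_{i'})/2$ and $\theta_i^-=(\theta_i-\theta_{i'})/2$. On the other pairs, put $a_i^-=0$ and $\theta_i^-=\theta_i$. We use two families of triples:
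\[
(\omega_i,b_i,c_i)=(\theta_i,\ a_i^-,\ 1)\qquad\text{and}\qquad(\omega_i,b_i,c_i)=\Big(\frac{\theta_i^-}{\norm{\theta_i^-}},\ \norm{\theta_i^-}a_i,\ \norm{\theta_i^-}\Big),
\]
with $0/0=0$. The following identities can be checked one pair at a time, using $\sigma_{i'}=-\sigma_i$:
\begin{equation}\label{eq:split}
\sum_i\sigma_i\theta_ia_i^T=\sum_{\text{families}}\sum_i\sigma_i\omega_ib_i^T,\qquad\sum_ic_ib_ia_i^T=\sum_ib_ib_i^T\ \text{ in each family}.
\end{equation}
For each family, define
\begin{gather*}
S=\sum_ib_ib_i^T,\qquad R=\sqrt\lambda\,(S+\lambda I)^{-1/2},\qquad\tilde b_i=Rb_i,\\
T=\sum_i\sigma_i\omega_i\tilde b_i^T,\qquad T'=\sum_i\sigma_ic_i\tilde b_ia_i^T.
\end{gather*}
Let $\Gamma$ be the sum of $\Gamma_0$, $\Gamma_H$ and the Gram matrices of $(\omega_i\otimes\tilde b_i)_i$ for the two families. This matrix does not depend on $\sigma$, and its diagonal is at most $4$.

\begin{lemma}\label{lem:T}
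In each family, $\norm{b_i}\lesssim\sqrt{w_i}$ and $\rho_i\norm{b_i}=O(\ell_i)$. Moreover,
\[
\Ex\norm T\lesssim\sqrt\lambda,\qquad\Ex\norm{T'}_F^2=O(n),\qquad\Ex\sum_i\inner{\theta_i}{T\tilde b_i}^2=O(n).
\]
\end{lemma}

Lemmas \ref{lem:high} and \ref{lem:T} bound the expectations of seven quantities. Call $\sigma$ \emph{good} if each is at most $14$ times its bound. This happens with probability at least $1/2$. For a good $\sigma$, we move $p_i$ to
\begin{equation}\label{eq:move}
q_i=u_i+\rho_i\frac{\theta_i+\delta_i}{\norm{\theta_i+\delta_i}},\qquad\text{where }\delta_i=-\frac1\lambda\sum_{\text{families}}c_iT\tilde b_i.
\end{equation}
If $\rho_i=0$, then $\delta_i=0$ and we put $q_i=p_i$.

\begin{lemma}\label{lem:core}
Sample $\sigma$ until it is good. Then $\norm{q_i-p_i}\le\ell_i/16$ for all $i$. For each fixed $\cS'$, with probability at least $1-2e^{-\lambda}$,
\[
\sup_{x\in\R^d}\Big|2\sum_{i:\,\sigma_i=1}K(x,q_i)-\sum_iK(x,p_i)\Big|\lesssim n^{1/4}.
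\]
\end{lemma}

All the operators above can be computed from Gram matrices of order $O(n)$. Hence the construction, including the test for goodness, takes expected polynomial time.

\subsection{Full algorithm}\label{sec:full}

One round of the algorithm has three steps.
\begin{enumerate}
\item Match the points by repeatedly removing a closest pair. This gives \eqref{eq:sep}.
\item Group the pairs by length, and choose a finite set of bandwidths for each group.
\item Apply Lemma \ref{lem:core} to each group and keep the moved points of color $+1$.
\end{enumerate}
The proof of the next lemma specifies the groups. For part (b) it also adds a tiny final perturbation.

\begin{lemma}\label{lem:round}
Let $P$ be a multiset of sufficiently large even size $n$. In expected polynomial time, one can find a multiset $Q$ of size $n/2$ that meets a prescribed one of the following guarantees with probability at least $1-2n^2e^{-\sqrt n}$.
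\begin{itemize}
\item[(a)] $\norm{\Kb_P-\Kb_Q}_\infty=O(n^{-3/4})$ for a given regular kernel $K$.
\item[(b)] $\norm{\Kb_P-\Kb_Q}_\infty\le n^{-3/4}\log^{O(1)}n$ for all Schoenberg kernels $K$.
\end{itemize}
The constants and the threshold for $n$ depend only on $K$ in (a) and are absolute in (b).
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $k$ be the stated size, with a sufficiently large constant. Take the least $t\ge0$ with $n=2^tk\ge2|P|/\eps$. Form a multiset of size $n$ by repeating each point of $P$ either $\lfloor n/|P|\rfloor$ or $\lceil n/|P|\rceil$ times. This changes every KDE by at most $|P|/n\le\eps/2$.

Now apply Lemma \ref{lem:round} $t$ times. The errors add up to $O(k^{-3/4})$ in case (a) and to $O(k^{-3/4}\log^{O(1)}k)$ in case (b). By the choice of $k$, this is at most $\eps/2$, and the failure probabilities add up to less than $0.1$.
\end{proof}

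\subsection{Lower bound}\label{sec:lower}

This part does not use the preceding notation.

\begin{lemma}\label{lem:rigid}
There is a constant $c_0\in(0,1/2]$ with the following property. For all large $B$, some $Y\in\{0,1\}^{B\times B}$ satisfies $\norm{Y-Z}_*\ge c_0B^{3/2}$ for every real matrix $Z$ with at most $c_0B^2$ nonzero entries.
\end{lemma}

Let $B=A^2$ be large, and identify $a\in[B]$ with $(a_1,a_2)\in[A]^2$. Suppose that $d\ge6B$. Write the first $4A+2B$ coordinates of $p\in\R^d$ as $(y_1,y_2,y_3,y_4,z,z')\in(\R^A)^4\times(\R^B)^2$. Define
\[
p_{ab}=(e_{a_1},e_{a_2},e_{b_1},e_{b_2},e_a,e_b,0),\qquad P_0=\{p_{ab}:Y_{ab}=1\}.
\]
Every $p_{ab}$ has squared norm $6$. Let $\mu$ be the counting measure on $P_0$.

Fix one of the functions $\eta(t)=t$ and $\eta(t)=e^t-1$. A \emph{test} is a product of at most eight factors $\eta(\inner vp+c)$ with $\norm v\le2$ and $|c|\le1$. The constant $1$ counts as a test.

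\begin{lemma}\label{lem:tests}
Let $\nu$ be a nonnegative measure supported on at most $c_0B^2$ points of $\R^d$. If $|\int f\,d(\nu-\mu)|\le\Delta$ for every test $f$, then $\sqrt B=O(\Delta+1)$.
\end{lemma}

To prove Theorem \ref{thm:lower}, we reweight a coreset so that it passes all tests. Part (a) uses $\eta(t)=e^t-1$, and part (b) uses $\eta(t)=t$.

\section{Conclusion and discussion}

The $\eps^{-2}$ barrier for high-dimensional KDE coresets comes from insisting on a subset. Without that requirement, the exponent is $4/3$ for every nonconstant Schoenberg kernel. It does not increase when we demand equal weights, or when the kernel and the bandwidth are chosen after the coreset is built.

Some logarithmic gaps remain. We have not decided whether the logarithms in Theorems \ref{thm:upper}(b) and \ref{thm:lower}(b) are needed. For the Gaussian kernel with $d\ll\eps^{-2/3}$, we do not address the factor $\sqrt{\log(1/\eps)}$ between our lower bound and the upper bound of \cite{PT2}. Our lower bounds also rely on nonnegative weights and say nothing about signed expansions.

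\appendix
\section{Omitted proofs}

\subsection{Proofs in Section \ref{sec:useful}}

\begin{proof}[Proof of Lemma \ref{lem:color}]
Let $G=I+\Gamma$, and let $v_i$ be the columns of $G^{1/2}$. Apply Theorem \ref{thm:gs} to the vectors $(v_i-v_{i'})/\sqrt{20}$, one for each pair. Then $G^{1/2}\sigma$ is $O(1)$-subgaussian.

If $M$ has columns $b_i$, then $\sum_i\sigma_ib_i=(MG^{-1/2})G^{1/2}\sigma$. We always have $\norm{MG^{-1/2}}_F\le\norm M_F$, which gives (i). If $M^TM\preceq r\Gamma$, then $\norm{MG^{-1/2}}\le\sqrt r$, which gives (ii).

For (iii), Theorem \ref{thm:comp} lets us replace $\sigma$ by $G^{-1/2}g$ with $g$ standard Gaussian. Let $X$ be the resulting matrix. The Frobenius bound, applied to $b_i=A_iv$ and to $b_i=A_i^Tv$ for unit $v$, gives $\norm{\Ex X^TX},\norm{\Ex XX^T}\le V$. The operator bound shows that the covariance of the entries has norm at most $r$. Now apply Theorem \ref{thm:bbh}.
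\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:subspace}]
The potential $\sum_i\int_{\rho_i}^\infty w(r)\,dr/r$ lies in $[0,2Ln]$. Adding a unit vector $v\perp E$ to $E$ increases it by $\sum_ig(\rho_i,\inner{\theta_i}v)$, which we call the gain of $v$.

Start with $E=\{0\}$. The candidates are the nonzero $\theta_k$ and, unless $W=\sum_iw_i\theta_i\theta_i^T$ vanishes, a top eigenvector of $W$. While some candidate has gain at least $\lambda$, add it to $E$ and recompute. This stops within $2Ln/\lambda=2L\lambda$ steps. At the end, $\norm W\le2\lambda$ because $g(\rho,t)\ge w(\rho)t^2/2$.

Now let $v\perp E$ be any unit vector, and put $t_i=\inner{\theta_i}v$. If $t_i^2\le7/8$, then \eqref{eq:w} gives
\[
g(\rho_i,t_i)\le w_i\big((1-t_i^2)^{-1/2}-1\big)\le3w_it_i^2.
\]
These indices contribute at most $6\lambda$.

For the other indices, choose $k$ maximizing $|t_k|$. The sine of the angle between two lines satisfies the triangle inequality, so $\sqrt{1-\inner{\theta_i}{\theta_k}^2}\le2\sqrt{1-t_i^2}$. Put $r_0=\rho_i\sqrt{1-t_i^2}$, so that $\rho_i\ge\sqrt8\,r_0$. By \eqref{eq:w},
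\[
g(\rho_i,\inner{\theta_i}{\theta_k})\ge\int_{2r_0}^{\rho_i}w(r)\frac{dr}r=\Omega\Big(\int_{r_0}^{\rho_i}w(r)\frac{dr}r\Big)=\Omega(g(\rho_i,t_i)).
\]
The gain of $\theta_k$ is less than $\lambda$, so these indices contribute $O(\lambda)$.
\end{proof}

\subsection{Proofs in Section \ref{sec:color}}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
We have $K_0(x,p_i)=K((u_x,0,\rho_x),\hat p_i)$. It therefore suffices to bound $F(x)=\sum_i\sigma_iK(x,\hat p_i)$ on $E\times\R^2$, a space of dimension $\lesssim\lambda$. If $x$ is farther than $n^L$ from every $\hat p_i$, then $|F(x)|\le1$. Moving $x$ by $n^{-L}$ changes $F$ by at most $1$, since $K$ is $n^{L/2}$-Lipschitz.

We assign a center $c$ to each remaining query $x$. Start with $c$ equal to some $\hat p_i$ within distance $n^L$ of $x$, and put $\tau=n^{-1/5}$. Let $v$ and $\vartheta_i$ be the unit vectors from the current $c$ towards $x$ and $\hat p_i$. Take them to be zero when the points coincide. While $\norm{x-c}\ge n^{-L}$ and some $i$ has $|\inner v{\vartheta_i}|>\tau$, replace $c$ by $c\pm\tau\varrho\vartheta_i$. Here the sign is that of $\inner v{\vartheta_i}$, and $\varrho$ is the power of two in $(\norm{x-c}/2,\norm{x-c}]$.

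A step multiplies $\norm{x-c}^2$ by at most $1-\tau^2/2$. So there are $O(L\tau^{-2}\log n)$ steps, each with $O(Ln\log n)$ possible outcomes. All final centers therefore lie in a set $\mathcal C$ that does not depend on $\sigma$, with
\[
\log|\mathcal C|\lesssim n^{2/5}\log^2n\lesssim\lambda.
\]

Move $x$ towards its final center until $r=\norm{x-c}$ is a multiple of $n^{-L}$. Now either $r=0$ or $|\inner v{\vartheta_i}|\le\tau$ for all $i$. Apply \eqref{eq:expand} with origin $c$ and the zero subspace. Writing $r_i=\norm{\hat p_i-c}$, we get
\[
F(x)=\sum_{j\ge0}\Big\langle\sum_i\sigma_i\,\alpha_j(r_i)\otimes\vartheta_i^{\otimes j},\ \alpha_j(r)\otimes v^{\otimes j}\Big\rangle,
\]
where $\alpha_j$ is a feature map of the $j$th coefficient kernel, so $\norm{\alpha_j(r)}\le1$. The terms with $j\ge4$ add up to at most $n\tau^4\le\sqrt\lambda$ in absolute value.

Let $j\le3$. The Gram matrix of the vectors $\alpha_j(r_i)\otimes\vartheta_i^{\otimes j}$ is one term in the expansion of $(K(\hat p_i,\hat p_k))_{ik}$, so it is $\preceq\Gamma$. By Lemma \ref{lem:color}(ii), their signed sum is $O(1)$-subgaussian. Replace $v^{\otimes j}$ by $v_1\otimes\dots\otimes v_j$. The norm of the resulting $j$-linear form is at most twice its largest absolute value on a $1/6$-net of the sphere. Such a net has at most $13^{\dim E+2}$ points. Hence the logarithm of the number of choices of $c$, $r$, $j$ and the net points is $\lesssim\lambda$. A union bound finishes the proof.
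\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:high}]
Fix $s$, and write $\chi=\chi^s$ and $\chi_i=\chi(p_i)$. The part of $H$ belonging to $s$ is $H^s=K_0^s\cdot f(2s\inner{z_x}{z_p})$, where $f(y)=e^y-1-y$. Iterating the identity $f(y)=(e^{y/2}-1)^2+2f(y/2)$ gives
\[
H^s(x,p)=\sum_{l\ge0}\gamma_l\inner{\chi(x_l)}{\chi(p)}^2,\qquad x_l=u_x+2^{-l}z_x,\quad\gamma_l=2^le^{-s\rho_x^2(1-4^{-l})}.
\]
Since $\norm{\chi(x)}^2=1-e^{-s\rho_x^2}$, convexity of the exponential yields
\[
\sum_l\gamma_l\norm{\chi(x_l)}^2=\sum_l2^le^{-s\rho_x^2}\big(e^{s\rho_x^2/4^l}-1\big)\le\sum_l2^{-l}=2.
\]
Thus $|\sum_i\sigma_iH^s(x,p_i)|\le2\norm{\sum_i\sigma_i\chi_i\chi_i^T}$, which proves the first claim.

Next we show that $\norm{\sum_i\chi_i\chi_i^T}=O(m_s\lambda)$. This is the norm of the Gram matrix $(X^s(p_i,p_k))_{ik}$. By Schur's inequality we may drop the factor $e^{-s\norm{u_i-u_k}^2/2}$. The entries that remain are
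\[
e^{-s(\rho_i^2+\rho_k^2)/2}\big(s\inner{z_i}{z_k}+f(s\inner{z_i}{z_k})\big).
\]
The first summand gives a matrix of norm $\norm{\sum_is\rho_i^2e^{-s\rho_i^2}\theta_i\theta_i^T}$. This is $O(m_s\lambda)$ by \eqref{eq:w} and Lemma \ref{lem:subspace}.

For the second summand we use
\[
0\le e^{-b^2/2}f(b\xi)\le4(e^{\xi^2/2}-1)\qquad(b\ge0,\ \xi\in\R).
\]
For $|\xi|\le1$ this follows from $f(b\xi)\le\xi^2e^b$. For $|\xi|>1$ it follows from $f(b\xi)\le e^{b|\xi|}\le e^{(b^2+\xi^2)/2}$. Take $t=\inner{\theta_i}{\theta_k}$, $b=\sqrt s\rho_k$ and $\xi=\sqrt s\rho_it$. The $(i,k)$ entry is then at most
\[
4\big(e^{-s\rho_i^2(1-t^2)/2}-e^{-s\rho_i^2/2}\big)=4\int_{\rho_i\sqrt{1-t^2}}^{\rho_i}sr^2e^{-sr^2/2}\frac{dr}r=O(m_s\,g(\rho_i,t)).
\]
By Lemma \ref{lem:subspace}, each column of this symmetric nonnegative matrix has sum $O(m_s\lambda)$. This also bounds its norm.

Finally, apply Lemma \ref{lem:color}(iii) to $A_i=\chi_i\chi_i^T$ on the span of the $\chi_i$, with $r=|\cS|$. We obtain
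\[
\Ex\Big\lVert\sum_i\sigma_i\chi_i\chi_i^T\Big\rVert=O\big(\sqrt{m_s\lambda}+n^{1/5}\log^{3/2}n\big)=O(m_s\sqrt\lambda).
\]
Multiply by $\pi_s$ and sum over $s$.
\end{proof}

\subsection{Proofs in Section \ref{sec:move}}

\begin{proof}[Proof of Lemma \ref{lem:T}]
We have $|\rho_i-\rho_{i'}|\le\ell_i$. On a far pair, $\rho_i$ and $\rho_{i'}$ are therefore within a factor of $2$, and so are $w_i$ and $w_{i'}$. This gives $\norm{b_i}\lesssim\sqrt{w_i}$ in both families.

On a pair that is not far, $\rho_i\norm{b_i}\le\rho_i\le2\ell_i$. On a far pair, $\norm{\theta_i^-}\le\ell_i/\rho_i$, which handles the second family. For the first family, write the $s$-component of $a_i$ as $\sqrt{\pi_s}f(\sqrt s\rho_i)\phi_s(u_i)$, where $f(r)=\sqrt2\,re^{-r^2}$. The functions $rf(r)$ and $rf'(r)$ are bounded, and $\norm{\phi_s(u_i)-\phi_s(u_{i'})}\le\sqrt{2s}\,\ell_i$. Hence the $s$-component of $a_i^-$ has norm $O(\sqrt{\pi_s}\,\ell_i/\rho_i)$, and $\rho_i\norm{a_i^-}=O(\ell_i)$.

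Now $\norm R\le1$ and $\sum_i\tilde b_i\tilde b_i^T=RSR\preceq\lambda I$. On far pairs, $\theta_i^-(\theta_i^-)^T\preceq(\theta_i\theta_i^T+\theta_{i'}\theta_{i'}^T)/2$. So in both families
\[
\Big\lVert\sum_i\norm{\tilde b_i}^2\omega_i\omega_i^T\Big\rVert\lesssim\Big\lVert\sum_iw_i\theta_i\theta_i^T\Big\rVert\le2\lambda.
\]
Lemma \ref{lem:color}(iii) with $r=1$ gives the bound on $T$. Part (i) gives the bound on $T'$. By part (ii), each $\inner{\theta_i}{T\tilde b_i}$ is $O(1)$-subgaussian, which gives the last bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
Conditioning on goodness at most doubles the failure probability in Lemma \ref{lem:zero}. Assume that $\sigma$ is good. The bounds on the moves use nothing else. For the error bound, assume also that the conclusion of Lemma \ref{lem:zero} holds.

\emph{Size of the moves.} We have $\delta_i\perp E$. By goodness, Lemma \ref{lem:T} and $\sum_i\tilde b_i\tilde b_i^T\preceq\lambda I$,
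\[
\norm{\delta_i}\lesssim\sqrt{w_i/\lambda},\qquad\rho_i\norm{\delta_i}\lesssim\ell_i/\sqrt\lambda,\qquad\sum_i\inner{\delta_i}v^2\lesssim1,\qquad\sum_i\inner{\delta_i}{\theta_i}^2\lesssim1
\]
for every unit vector $v$. Since $n\ge L^{C_0}$, we have $\norm{\delta_i}\le1/20$.

Let $\theta_i'=(1+\beta_i)(\theta_i+\delta_i)$ be the unit vector in \eqref{eq:move}. If $\rho_i=0$, put $\beta_i=0$ and $\theta_i'=0$. Then $|\beta_i|=O(|\inner{\delta_i}{\theta_i}|+\norm{\delta_i}^2)$. Since $n=\lambda^2$, it follows that $\sum_i\beta_i^2\lesssim1$. Also $\norm{\theta_i'-\theta_i}\le2\norm{\delta_i}$, so
\begin{equation}\label{eq:disp}
\norm{q_i-p_i}\lesssim\min\{\rho_i,\ell_i\}/\sqrt\lambda.
\end{equation}
In particular, $\norm{q_i-p_i}\le\ell_i/16$.

Fix a query $x$. Put $t_i=\inner{\theta_i}{\theta_x}$, $t_i'=\inner{\theta_i'}{\theta_x}$ and $e_i=\inner{\delta_i}{\theta_x}$. Then $t_i'-t_i=e_i+\beta_i(t_i+e_i)$, and
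\begin{equation}\label{eq:sq}
\sum_i(t_i'-t_i)^2\lesssim1,\qquad\sum_iw_it_i^2\le2\lambda.
\end{equation}
The move preserves $u_i$ and $\rho_i$, so $K_j(x,q_i)=K_j(x,p_i)$ for all $j$. The error at $x$ is therefore
\begin{multline*}
\sum_i\sigma_iK_0(x,p_i)+\sum_i\sigma_iH(x,p_i)+\sum_i\inner{a_i}{a_x}\big((1+\sigma_i)t_i'-t_i\big)\\
+\sum_i(1+\sigma_i)\big(H(x,q_i)-H(x,p_i)\big).
\end{multline*}
Lemmas \ref{lem:zero} and \ref{lem:high} bound the first two sums.

\emph{The third sum.} Write
\[
(1+\sigma_i)t_i'-t_i=(\sigma_it_i+e_i)+\sigma_ie_i+(1+\sigma_i)\beta_i(t_i+e_i).
\]
By \eqref{eq:split} and $R^{-2}=I+S/\lambda$,
\begin{align*}
\sum_i(\sigma_i\theta_i+\delta_i)a_i^T&=\sum_{\text{families}}\big(TR^{-1}-TRS/\lambda\big)=\sum_{\text{families}}TR,\\
\sum_i\sigma_i\delta_ia_i^T&=-\sum_{\text{families}}TT'/\lambda.
\end{align*}
Both operators have norm $\lesssim\sqrt\lambda$, which bounds the first two contributions. By Cauchy--Schwarz, the last contribution is
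\[
\lesssim\Big(\sum_i\beta_i^2\Big)^{1/2}\Big(\sum_iw_i(t_i+e_i)^2\Big)^{1/2}\lesssim\sqrt\lambda.
\]

\emph{The fourth sum, for $|t_i|\le1/2$.} Here $|t_i'|\le0.6$. For $j\ge2$,
\[
|t_i'^{\,j}-t_i^j|\le j\,(0.6)^{j-2}\big(|t_i|+|t_i'-t_i|\big)|t_i'-t_i|.
\]
By \eqref{eq:decay}, $K_j(x,p_i)\le K_j(p_i,p_i)^{1/2}\lesssim2^{j/2}\sqrt{w_i}$. The sum over $j$ converges because $0.6\sqrt2<1$. By \eqref{eq:sq}, these indices contribute
\[
\lesssim\sum_i\sqrt{w_i}\,\big(|t_i|+|t_i'-t_i|\big)|t_i'-t_i|\lesssim\sqrt\lambda.
\]

\emph{The fourth sum, for $|t_i|>1/2$.} By \eqref{eq:sep}, each dyadic range of lengths contains at most one index with $\norm{x-p_i}<\ell_i/4$. Such indices contribute $O(L\log n)$ in total, since $|H|\le1$.

For every other index we show that
\begin{equation}\label{eq:big}
|H(x,q_i)-H(x,p_i)|\lesssim g_i/\sqrt\lambda,\qquad\text{where }g_i=g(\rho_i,t_i)\ge w_i/8.
\end{equation}
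This finishes the proof, because $\sum_ig_i=O(\lambda)$ by Lemma \ref{lem:subspace}. We have
\[
H(x,q_i)-H(x,p_i)=K(x,q_i)-K(x,p_i)-\inner{a_i}{a_x}(t_i'-t_i).
\]
The last term has absolute value $\lesssim w_i/\sqrt\lambda$. Put $r=\norm{x-p_i}\ge\ell_i/4$, so that $\norm{q_i-p_i}\le r/4$. By \eqref{eq:w}, \eqref{eq:decay} and \eqref{eq:disp},
\[
|K(x,q_i)-K(x,p_i)|\lesssim\frac{\min\{\rho_i,r\}}{\sqrt\lambda}\cdot\frac{w(r)}r.
\]
If $r>\rho_i$, then $\rho_iw(r)/r\le w_i$, and \eqref{eq:big} follows. Suppose that $r\le\rho_i$. Since $x\in E+\R\theta_x$, we also have $r\ge\rho_i\sqrt{1-t_i^2}$. So $r$ lies in the interval defining $g_i$, whose endpoints have ratio at least $2/\sqrt3$. By \eqref{eq:w}, $w(r)=O(g_i)$, and \eqref{eq:big} follows again.
\end{proof}

\subsection{Proofs in Section \ref{sec:full}}

\begin{proof}[Proof of Lemma \ref{lem:round}]
We bound the unnormalized error, which is $n$ times the error of the KDE. Match the points greedily. Of any two points, consider one that was removed first. Its pair was a closest pair at a time when both were present, which gives \eqref{eq:sep}. From a pair of length zero we keep one point, with no error.

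We use two observations about $K^s$ at bandwidth $h=s^{-1/2}$.
\begin{itemize}
\item[(O1)] The kernel is $1/h$-Lipschitz. So the pairs with $\ell_i\le h/n$ contribute error $O(1)$ in total, provided each kept point moves by at most $\ell_i$.
\item[(O2)] At most $n$ points with mutual distances at least $nh/4$ contribute at most $1+ne^{-n^2/64}\le2$ to the kernel sum at any query.
\end{itemize}

\emph{Part (a).} For $t\ge1$ we have $\pi[t,\infty)\le2(1-\kappa(t^{-1/2}))$ and $\pi[0,1/t]\le e\kappa(\sqrt t)$. By regularity, both tails decay polynomially. So there is a constant $L\ge2$ with $\int m_s\,d\pi\le L/2$.

Discard the mass of $\pi$ outside $[n^{-L},n^L]$, which is at most $L/n$. Cover this interval by a geometric grid $\cS$ with ratio at most $1+n^{-3/8}$ and $O(Ln^{3/8}\log n)\le n^{2/5}$ points. Split the mass at each $s$ between its two neighbors in $\cS$ so as to preserve its mean. This at most doubles $\int m_s\,d\pi$. Since $|\partial_s^2K^s|\le s^{-2}$, these steps change the kernel uniformly by $O(n^{-3/4})$.

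Apply Lemma \ref{lem:core} with $\cS'=\cS$ to the pairs with lengths in $[n^{-L},n^L]$. From every other pair, keep one point without moving it. By (O1), (O2) and \eqref{eq:sep}, those other pairs contribute $O(1)$. The total error is $O(n^{1/4})$.

\emph{Part (b).} It suffices to treat $K^s$ for all $s>0$ and then integrate. Cover $[n^{-4},n^2]$ by $O(\log n)$ intervals $[s_0,2s_0]$. Let $\cS$ consist of $m=\lceil\log n\rceil$ Chebyshev nodes in each interval. On $[s_0,2s_0]$ we have $|\partial_s^mK^s|\le m!/s_0^m$, and the monic node polynomial is at most $2(s_0/4)^m$ in absolute value. Interpolation therefore writes $K^s$ as a combination of the kernels at the nodes, up to a uniform error $2\cdot4^{-m}\le2/n$. The absolute values of the coefficients sum to $O(\log m)$, the Lebesgue constant of the nodes. Take $\pi$ uniform on $\cS$ and $L=e^5\log n$.

For each integer $c$, let group $c$ consist of the pairs with $n^c\le\ell_i<n^{c+1}$. Scale each nonempty group by $n^{-c}$, apply Lemma \ref{lem:core}, and scale back. Take a union bound over the groups and over the singletons $\cS'$. With probability at least $1-2n^2e^{-\sqrt n}$, every group $c$ has error at most $n^{1/4}\log^{O(1)}n$ at all bandwidths $h\in[n^{c-1},n^{c+2}]$.

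We now perturb the kept points of positive length, one at a time, to prevent collisions. For $q_i$, consider the $n$ positions $q_i+j\ell_in^{-4}v$ with $0\le j<n$, where $v$ is a fixed unit vector. Each earlier point is at distance less than $\ell_i/(2n^4)$ from at most one of them. Move $q_i$ to a position that no earlier point rules out. Afterwards,
\[
\norm{q_i-p_i}\le\ell_i/8,\qquad\norm{q_i-q_k}\ge\min\{\ell_i,\ell_k\}/(2n^4).
\]

Fix $h$. There are three kinds of groups.
\begin{itemize}
\item The groups with $h>n^{c+2}$ contribute $O(1)$ by (O1).
\item At most four groups have $n^{c-1}\le h\le n^{c+2}$. Their points were perturbed by at most $h/n$, which adds $O(1)$ to the bound above.
\item In the remaining groups, $\ell_i>nh$. Their input points contribute at most $2$, by \eqref{eq:sep} and (O2). Their output points with $\ell_i\ge n^5h$ also contribute at most $2$. The other output points fall into $O(\log n)$ ranges $\ell_0\le\ell_i<2\ell_0$ with $\ell_0\ge nh$. Within one range they are $\ell_0/2$-separated, so each range contributes at most $2$.
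\end{itemize}
The total error is at most $n^{1/4}\log^{O(1)}n$.
\end{proof}

\subsection{Proofs in Section \ref{sec:lower}}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Let $S$ be a $B\times B$ matrix of independent uniform signs. Fix a set $\Omega$ of at most $B^2/2$ positions, and let $f(S)$ be the nuclear distance from $S$ to the matrices supported on $\Omega$. The function $f$ is convex and $\sqrt B$-Lipschitz in the Frobenius norm.

Let $S_0$ be $S$ with its entries in $\Omega$ set to zero. Pairing with $S_0$ gives $f(S)\ge B^2/(2\norm{S_0})$. By Jensen's inequality and the standard bound for random matrices \cite[Section 4.4]{Ver}, $\Ex\norm{S_0}\le\Ex\norm S=O(\sqrt B)$. So the median of $f$ is at least $2c_1B^{3/2}$ for an absolute $c_1>0$. By Theorem \ref{thm:conc},
\[
\Pr[f(S)\le c_1B^{3/2}]\le4e^{-c_1^2B^2/16}.
\]
There are at most $(e/c_0)^{c_0B^2}$ sets $\Omega$ of size $\lfloor c_0B^2\rfloor$. If $c_0\le c_1/4$ is small enough and $B$ is large, some $S$ has $f(S)>c_1B^{3/2}$ for all of them. Put $Y=(S+\mathbf1\mathbf1^T)/2$. Then $\norm{Y-Z}_*\ge(\norm{S-2Z}_*-B)/2\ge c_0B^{3/2}$ for every $Z$ as in the statement.
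\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tests}]
Put $\zeta(t)=-\eta(t)\eta(-t)$, which equals $t^2$ or $2\cosh t-2$. For both choices of $\eta$:
\begin{itemize}
\item $\eta(t)\ge t$ and $\zeta(t)\ge t^2$ for all $t$;
\item $\eta(t)\le t+t^2$ for $|t|\le1$, and $\zeta(t)\le t^2+t^4$ for $|t|\le2$.
\end{itemize}
Call a function \emph{cheap} if it is a linear combination of tests whose coefficients have total absolute value $O(B)$. Its integrals under $\mu$ and $\nu$ then differ by $O(B\Delta)$.

For $p\in\R^d$, define the nonnegative vectors $\xi_l=\zeta(y_l)/\zeta(1)\in\R^A$, applying $\zeta$ to each coordinate. Put $\psi=\xi_1\otimes\xi_2$ and $\psi'=\xi_3\otimes\xi_4$. At $p_{ab}$ we have $\psi=e_a$ and $\psi'=e_b$, so $\int\psi\psi'^T\,d\mu=Y$. Let $N=\int\psi\psi'^T\,d\nu$. We show that $N$ is close both to a sparse matrix and to $Y$.

\emph{$N$ is close to a sparse matrix.} The function
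\[
\Psi=\sum_{l=1}^4\Big((\norm{\xi_l}^2-1)^2+\sum_{\alpha\ne\beta}\xi_{l,\alpha}\xi_{l,\beta}\Big)
\]
is nonnegative and vanishes on $P_0$. It is cheap because $A^2=B$. Hence $\int\Psi\,d\nu=O(B\Delta)$.

We claim that, at every $p$, the matrix $\psi\psi'^T$ is within nuclear distance $16\Psi$ of a matrix with at most one nonzero entry. Let $\bar\xi_l$ be $\xi_l$ with all coordinates but a largest one set to zero. Then
\[
\sum_{\alpha\ne\beta}\xi_{l,\alpha}\xi_{l,\beta}\ge\norm{\xi_l}_1\big(\norm{\xi_l}_1-\norm{\xi_l}_\infty\big)\ge\norm{\xi_l}\,\norm{\xi_l-\bar\xi_l}.
\]
If all four norms $\norm{\xi_l}$ lie in $[1/2,2]$, replace the $\xi_l$ by $\bar\xi_l$ one at a time. This changes $\psi\psi'^T$ by at most $8\sum_l\norm{\xi_l-\bar\xi_l}\le16\Psi$ in nuclear norm. Otherwise $\Psi\ge9/16$, and the zero matrix works, because
\[
\norm{\psi\psi'^T}_*\le\max_l\norm{\xi_l}^4\le2+2\Psi\le16\Psi.
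\]
Summing over the atoms of $\nu$ gives a matrix $Z$ with at most $c_0B^2$ nonzero entries and $\norm{N-Z}_*=O(B\Delta)$.

\emph{$N$ is close to $Y$.} Fix an orthogonal $B\times B$ matrix $U$. Put $\omega=Uz+z'$ and $\varphi=U\psi+\psi'$, and let $v$ be uniform on $\{\pm B^{-1/2}\}^B$. Define
\begin{multline*}
F=2\sum_a\psi_a\big(1-\eta(1-\inner{Ue_a}\omega)\big)+2\sum_b\psi_b'\big(1-\eta(1-\omega_b)\big)\\
-B\,\Ex_v\zeta(\inner v\omega)-\norm\psi^2-\norm{\psi'}^2.
\end{multline*}
The linear forms $\inner{Ue_a}\omega$, $\omega_b$ and $\inner v\omega$ in $p$ have norm $\sqrt2$, so $F$ is cheap. We have $1-\eta(1-t)\le t$, the vectors $\psi,\psi'$ are nonnegative, and $B\,\Ex_v\inner v\omega^2=\norm\omega^2$. So at every $p$,
\[
F\le2\inner\varphi\omega-\norm\omega^2-\norm\psi^2-\norm{\psi'}^2\le\norm\varphi^2-\norm\psi^2-\norm{\psi'}^2=2\inner{U\psi}{\psi'}.
\]
At $p_{ab}$ we have $\omega=\varphi$, so the second inequality is an equality. At this point we also have $\inner{Ue_a}\omega=\omega_b=1+U_{ba}$ and $\norm\omega\le2$. The first inequality therefore loses at most
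\[
4U_{ba}^2+B\,\Ex_v\inner v\omega^4\le4U_{ba}^2+48/B.
\]
These losses sum to at most $52B$ over all $(a,b)$. Consequently,
\[
2\operatorname{tr}(UN)\ge\int F\,d\nu\ge\int F\,d\mu-O(B\Delta)\ge2\operatorname{tr}(UY)-O(B(\Delta+1)).
\]
Maximizing over $U$ gives $\norm{Y-N}_*=O(B(\Delta+1))$. By Lemma \ref{lem:rigid},
\[
c_0B^{3/2}\le\norm{Y-Z}_*=O(B(\Delta+1)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
Evaluating a weighted coreset at one of its own points shows that each weight is at most $1+\eps\le2$.

Let $P$ consist of $M$ translates of $P_0$, whose origins are the centers of disjoint balls of radius $R$. Suppose that $P$ has a weighted coreset with at most $c_0MB^2$ points. Some ball contains at most $c_0B^2$ of them, and we may assume that it is centered at $0$. Let $\nu_0$ be the part of the coreset in this ball, with its weights multiplied by $|P|\le MB^2$.

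The total weight of the coreset is bounded in terms of $M$ and $B$. So if $R$ was chosen large enough in terms of $M$ and $B$, then
\[
\Big|\int e^{-\norm{x-p}^2}\,d(\nu_0-\mu)(p)\Big|\le\eps MB^2+1\qquad(\norm x\le8).
\]
Put $d\nu=e^{6-\norm p^2}d\nu_0$. Since $\norm p^2=6$ on $P_0$, we get $|\int e^{\inner vp}\,d(\nu-\mu)|=O(\eps MB^2+1)$ for $\norm v\le16$. For $\eta(t)=e^t-1$, every test is a combination of at most $2^8$ such exponentials with bounded coefficients. Lemma \ref{lem:tests} gives
\begin{equation}\label{eq:contra}
\sqrt B\le C_1(\eps MB^2+1)
\end{equation}
for an absolute constant $C_1$.

Put $c=1/(2C_1)$ and $B_*=\min\{d/6,(c/\eps)^{2/3}\}$. Suppose first that $B_*$ exceeds a large constant. Let $B$ be the largest perfect square not exceeding $B_*$, and let $M=\lfloor c/(\eps B^{3/2})\rfloor\ge1$. Then \eqref{eq:contra} fails. Every weighted coreset thus has more than $c_0MB^2=\Omega(\sqrt{B_*}/\eps)$ points, as claimed.

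If $B_*$ is bounded, the claim is only $\Omega(1/\eps)$. Here we use the example of \cite{Phi}: take $\lfloor1/(3\eps)\rfloor$ points that are very far apart. The KDE is at least $3\eps$ at each of them. A coreset with fewer points, all of weight at most $2$, has value less than $\eps$ at one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Let $P=P_0$ and $\bar\mu=\mu/|P_0|$. Suppose that $d>6B+c_0B^2$ and that $\nu_0$ is a weighted $\eps$-coreset with at most $c_0B^2$ points. Choose a unit vector $u$ orthogonal to the supports of $\mu$ and $\nu_0$. For a unit vector $v\perp u$ and $\tau\ge1$, let
\[
G(t)=\iint e^{-s(\tau+\norm p^2-2t\inner vp)}\,d\pi(s)\,d(\nu_0-\bar\mu)(p).
\]
For real $|t|\le1$, this is the error at the query $tv+\sqrt{\tau-t^2}\,u$. Hence $|G(t)|\le\eps$ there. For complex $|t|<1$, the function $G$ is analytic. Its modulus is at most the sum of the two KDEs at the query belonging to $\operatorname{Re}t$, so $|G(t)|\le3$.

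We now truncate the Taylor series and apply Markov's polynomial inequality, a device also used in \cite{Tai}. By Cauchy's estimates, the Taylor polynomial of degree $m=\lceil\log_2(1/\eps)\rceil\ge8$ is bounded by $\eps+3\cdot2^{-m}\le4\eps$ on $[-1/2,1/2]$. Thus $|G^{(j)}(0)|=O(\eps')$ for $0\le j\le8$, where $\eps'=\eps\log^{16}(1/\eps)$. That is,
\begin{equation}\label{eq:mom}
\Big|\iint\inner vp^js^je^{-s(\tau+\norm p^2)}\,d\pi(s)\,d(\nu_0-\bar\mu)(p)\Big|=O(\eps').
\end{equation}
This extends to all $\norm v\le1$, since the component of $v$ along $u$ has no effect.

Next we make the radial factor independent of $j$. We have
\[
(1-e^{-s})^8=s^j\Big(\int_0^1e^{-sy}\,dy\Big)^j(1-e^{-s})^{8-j}=s^j\int e^{-sy}\,d\varsigma_j(y)
\]
for a signed measure $\varsigma_j$ on $[0,8]$ of total variation at most $2^8$. Put
\[
\Theta(r)=\int(1-e^{-s})^8e^{-s(1+r)}\,d\pi(s).
\]
This is positive because the kernel is not constant. Integrating \eqref{eq:mom} with $\tau=1+y$ against $\varsigma_j$ gives
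\[
\Big|\int\inner vp^j\,\Theta(\norm p^2)\,d(\nu_0-\bar\mu)(p)\Big|=O(\eps')\qquad(0\le j\le8).
\]

Let $d\nu=|P_0|\,\Theta(\norm p^2)\Theta(6)^{-1}d\nu_0$. By polarization, every test for $\eta(t)=t$ is a combination of the powers $\inner vp^j$ with bounded total coefficient. So Lemma \ref{lem:tests} applies with $\Delta=O(B^2\eps')$ and gives $\sqrt B=O(B^2\eps'+1)$, with constants depending on the kernel.

Let $B$ be the largest perfect square below $c(\eps')^{-2/3}$, where $c>0$ is small. For small $\eps$ the last inequality fails, and $d\ge\eps^{-4/3}$ implies $d>6B+c_0B^2$. Every weighted coreset therefore has more than $c_0B^2=\Omega(\eps^{-4/3}/\log^{22}(1/\eps))$ points.
\end{proof}

\end{document}
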